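\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\p#1{{\left({#1}\right)}}
\def\n#1{{\left\|{#1}\right\|}}
\def\jp#1{{\left\langle{#1}\right\rangle}}

\title[New scattering channels]{New scattering channels and\\
many-body Schr\"odinger operators\\ with integrable potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Asymptotic completeness is shown to fail for four or more quantum
particles on the line with smooth, bounded and integrable pair
potentials. In every dimension, the monotone majorant in the short range
condition cannot be replaced by the supremum over spheres. The missing
states form a channel in which two clusters separate more slowly than
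their momentum prescribes. The same channel is found for three particles
with an explicit Wigner-von Neumann interaction.
\end{abstract}
\maketitle

\section{Introduction}
We consider the Hamiltonian
\[
H=-\sum_{j=1}^N\frac1{2m_j}\Delta_{r_j}+\sum_{i<j}V_{ij}(r_j-r_i)
\]
of $N$ particles in $\R^n$, with the centre of mass removed. All
potentials are real and bounded. A partition $\mathcal C$ of the
particles into at least two clusters splits the configuration space into
an internal part $X^{\mathcal C}$ and an intercluster part
$X_{\mathcal C}$, whose momentum is denoted by $D_{\mathcal C}$. We call
$\psi$ a {\it scattering state} if
\begin{equation}\label{scat}
\lim_{t\to+\infty}
\n{e^{-itH}\psi-\chi\otimes e^{-iS(t,D_{\mathcal C})}u}=0
\end{equation}
for some $\mathcal C$, some eigenfunction $\chi$ of the internal
Hamiltonian, some $u\in L^2(X_{\mathcal C})$, and some real measurable
function $S$. Here $\chi=1$ if all clusters are single particles.
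{\it Asymptotic completeness} means that scattering states and
eigenfunctions of $H$ span a dense subspace. The phase $S$ is usually
prescribed. We leave it free, so that our negative results apply to
wave operators with any modifier of this form.

Asymptotic completeness for short range potentials was proved by Sigal
and Soffer \cite{SS}, and other proofs were given by Graf \cite{G},
Yafaev \cite{Y1} and Skibsted \cite{Sk}. It holds for every $N$ under
the Enss condition
\begin{equation}\label{enss}
\int_0^\infty\sup_{|y|\geq r}|V_{ij}(y)|\,dr<\infty,
\end{equation}
see \cite[Chapter 6]{DG}. Derezi\'nski \cite{D} treated long range
potentials whose decay exponent exceeds $\sqrt3-1$, and Yafaev \cite{Y2}
found counterexamples for exponents below $1/2$.

For two particles on the line, the classical condition is weaker than
\eqref{enss}. It is $V\in L^1(\R)$, which makes the difference of the
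resolvents trace class (see \cite{RS}). This raises the question whether
integrability of the pair potentials suffices for $N$ particles as well.
More generally, can \eqref{enss} be replaced by
\begin{equation}\label{int}
\int_0^\infty\sup_{|y|=r}|V_{ij}(y)|\,dr<\infty\,?
\end{equation}
To our knowledge this has remained open. We answer it in the negative,
by showing the following:
\begin{itemize}
\item
A short range force can lock the group velocity of a wave in a decaying
Bragg grating to the velocity of another particle, and this creates a new
channel (Sections \ref{S2} and \ref{S3}).
\item
A Wigner-von Neumann potential is such a grating (Section \ref{S4}).
\item
An integrable potential can act as such a grating on a bound pair
(Section \ref{S5}).
\end{itemize}

Let us state the results. We say that $H$ has an {\it extra channel} if
its absolutely continuous subspace contains a non-zero vector orthogonal
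to all scattering states. This excludes asymptotic completeness. Our main
result is Theorem \ref{main}, which contains the following:
\medskip
\begin{thm}\label{thm1}
Let $n\geq1$, let $N\geq4$, and let $m_1,\dots,m_N>0$. There are smooth
pair potentials which vanish at infinity and satisfy \eqref{int}, such
that $H$ has an extra channel. In particular, for $N\geq4$ particles on
the line, asymptotic completeness fails for some
$V_{ij}\in L^1(\R)\cap L^\infty(\R)$.
\end{thm}
\medskip
Only one potential in this example violates \eqref{enss}, and its
integral \eqref{int} can be made arbitrarily small. The construction
needs four particles, and we do not decide the case $N=3$ of
\eqref{int}. Three particles are enough, however, if one potential is
allowed to be conditionally integrable. The next result is a special case
of Theorem \ref{wvn}.
\medskip
\begin{thm}\label{thm2}
Let $n=1$ and $N=3$, with arbitrary masses. Let $k>0$, let
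$\gamma,c\in\R\setminus0$, and let
\begin{equation}\label{range}
\frac12<\beta<1,\qquad 1<\kappa<\frac{2+\beta}{1+2\beta}.
\end{equation}
Then $H$ has an extra channel for
\[
V_{12}(y)=2\gamma\jp{y}^{-\beta}\cos2ky,\qquad
V_{23}(y)=c\jp{y}^{-\kappa},\qquad V_{13}=0.
\]
\end{thm}
\medskip
Here $\jp y=(1+|y|^2)^{1/2}$. We remark that for each of these potentials
the two-body wave operators exist, and their range is the absolutely
continuous subspace (see \cite{BD}, \cite{CK}, and also \cite{JM} for
resolvent estimates). Thus, on the line, both theorems describe a
many-body effect. In this they differ from the recent examples of Becker
and Yang \cite{BY}, where a decaying potential in higher dimensions
destroys the continuous spectrum of a two-body operator.

The proofs of completeness in \cite{G} and \cite{Y1} rest on estimates,
at a critical weight, for observables which vanish on the free classical
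orbits. These estimates force the velocity of a cluster to agree with its
momentum divided by its mass. In our channel this relation breaks down.
Two clusters of reduced mass $1$ have relative momentum $\pm k$, but
repeated reflections make them separate at a speed $v<k$. This is
possible only if their energy converges to a single resonant value. The
excess energy is absorbed by one more particle, which moves along with
them, and whose kinetic energy provides the continuous spectrum.

Several ingredients are borrowed. Constructing a channel from an
asymptotic solution confined to a widening well is the strategy of Yafaev
\cite{Y2}. The description of a weak grating by a Dirac operator is
coupled mode theory (see \cite{GWH}). The expansion around a Gaussian in
Section \ref{S2} is of the type used by Hagedorn \cite{H}. The
enhancement of scattering by a closed channel, used in Section \ref{S5},
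goes back to Feshbach \cite{F}.

\section{Asymptotic solutions of a two component model}\label{S2}
In this section we construct approximate solutions of a model equation,
to which both examples will be reduced. We write $D=-i\partial$ and
$x=(x_1,x')\in\R\times\R^{n-1}$. The primed variables are absent if
$n=1$. The notation $A\asymp B$ means that $A/B$ lies between two
positive constants.

Let $k,\mu>0$, let $\beta,\kappa$ satisfy \eqref{range}, and set
$\eta=(1+\beta)/(1+\kappa)$. Then
\begin{equation}\label{eta}
\beta<\frac{1+2\beta}3<\eta<\frac{1+\beta}2<\frac{3+2\beta}5<1.
\end{equation}
Take real functions $\zeta_\pm\in C_0^\infty(\R^{n-1})$, supported in the
unit ball, such that $\zeta_\pm(u)^2=1\pm|u|^2$ for $|u|\leq1/2$. If
$n=1$, we put $\zeta_\pm=1$. For $z_1,y_1>0$ we set
\begin{equation}\label{gW}
\begin{aligned}
&q(z)=\zeta_-\big(z_1^{-(1+\eta-\beta)/2}z'\big),\qquad
g(z)=z_1^{-\beta}q(z)^2,\\
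&W(y)=c\,y_1^{-\kappa}\,\zeta_+\big(y_1^{-1+\beta/(2\eta)}y'\big)^2.
\end{aligned}
\end{equation}
We also set
\[
\Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
M=\begin{pmatrix}\gamma_0&\gamma\\\gamma&\gamma_0\end{pmatrix},
\]
and assume that the real constants $c,\gamma,\gamma_0$ satisfy one of the
conditions
\begin{itemize}
\item[(A)] $c>0$ and $\gamma_0=\gamma<0$;
\item[(B)] $n=1$, $c\neq0$, $\gamma\neq0$ and $\gamma_0=0$.
\end{itemize}
The model operator acts on $\C^2$-valued functions of
$(x,z)\in\R^{2n}$ and is given by
\[
K=\frac1{2\mu}D_x^2+k\Sigma D_{z_1}+\frac12D_{z'}^2+g(z)M+W(x-z).
\]
It will only be applied to functions supported where $z_1$ and $x_1-z_1$
are large and positive. Let $I=[k/3,k/2]$.
\medskip
\begin{prop}\label{model}
There are a continuous function $\nu>0$ on $I$ and, for
$a\in C_0^\infty(I)$, smooth functions $\Phi_a(t,x,z)$, $t\geq t_0$,
depending linearly on $a$, with the following properties. The support of
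$\Phi_a(t)$ is compact, and
\begin{equation}\label{supp}
z_1\asymp t,\qquad x_1-z_1\asymp t^\eta
\end{equation}
on it. We have $\n{\Phi_a(t)}\to\n{\nu a}_{L^2(I)}$ as $t\to\infty$, and
\begin{gather}
\n{D_{z_1}^jD_{z'}^l\Phi_a}\leq C_{jl}\,t^{-(j+|l|/2)\beta},
\label{der}\\
\n{(K-i\partial_t)\Phi_a}\leq Ct^{-2\beta},\qquad
\n{K\Phi_a-\Phi_{\tilde a}}\leq Ct^{-\beta},\label{eq}
\end{gather}
where $\tilde a(v)=\mu v^2a(v)/2$. The constants may depend on $a$.
\end{prop}
\medskip
The rest of this section is devoted to the proof. We look for $\Phi_a$ in
the form
\[
\Phi_a(t,x,z)=t^{-1/2}e^{i\mu x_1^2/2t}a(v)f(t,v,x',z),\qquad v=x_1/t.
\]
On the amplitude $af$, the operator $D_{x_1}$ acts as
$\mu v+t^{-1}D_v$, and $K-i\partial_t$ acts as
$K_v-i\partial_t+(2\mu t^2)^{-1}D_v^2$, where
\begin{align*}
&K_v=k\Sigma D_{z_1}+T+g(z)M+W(vt-z_1,x'-z'),\\
&T=\frac1{2\mu}D_{x'}^2+\frac12D_{z'}^2.
\end{align*}
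Moreover $g$ and $W$ are $O(t^{-\beta})$ on the set \eqref{supp}. Hence
Proposition \ref{model} follows from the next lemma, in which the norms
are those of $L^2(dx'dz)$.
\medskip
\begin{lem}\label{frozen}
There is a smooth function $f(t,v,x',z)$, $t\geq t_0$, $v\in I$, which is
supported where $z_1\asymp t$, $vt-z_1\asymp t^\eta$ and
$|x'|+|z'|\leq t$, such that, uniformly in $v$, the norm $\n f$ converges
to a positive continuous function $\nu(v)$, and
\begin{gather}
\n{(K_v-i\partial_t)f}\leq Ct^{-2},\label{feq}\\
\n{(t^{-1}D_v)^mD_{z_1}^jD_{x',z'}^lf}
\leq C_{mjl}\,t^{-(m+j+|l|/2)\beta}.\label{fder}
\end{gather}
\end{lem}
\medskip
In proving it we may assume $c>0$. Indeed, in case (B), replacing $f$ by
$\bar f$ changes $(\gamma,c)$ into $(-\gamma,-c)$.

We first diagonalise the leading part of the operator. Set $A=v-k\Sigma$.
The larger eigenvalue of $pA+M$ is
$vp+\gamma_0+(k^2p^2+\gamma^2)^{1/2}$. From now on $p$ denotes the point
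where this is minimal, and $\lambda$ the minimum:
\[
p=-\frac{|\gamma|v}{k\sqrt{k^2-v^2}},\qquad
\lambda=\gamma_0+|\gamma|\sqrt{1-v^2/k^2}.
\]
We note that
\begin{equation}\label{sign}
\lambda-vp=\gamma_0+\frac{|\gamma|}{\sqrt{1-v^2/k^2}}>0,
\qquad\text{and $\lambda<0$ in case (A)}.
\end{equation}
Let $e_1,e_2$ be real orthonormal eigenvectors of $pA+M$, smooth in $v$,
with eigenvalues $\lambda$ and $\lambda-d$, $d>0$. Matrix entries will
refer to this basis. Since $p$ is a critical point of the eigenvalue, we
have $A_{11}=0$. Hence $M_{11}=\lambda$, and $A_{12}\neq0$ because
$\det A=v^2-k^2\neq0$.

Next we fix the scales. Let
\[
Y=\p{\frac{c\kappa}{\beta(\lambda-vp)}}^{1/(1+\kappa)}(vt)^\eta,\qquad
\omega=t^{-(1+\eta)/2},\qquad w=t^{(1+2\beta+\eta)/4},
\]
and introduce $s=(s_1,s')\in\R^{2n-1}$ by
\[
y=vt-z_1=Y+ws_1,\qquad (x',z')=\omega^{-1/2}s'.
\]
By \eqref{eta}, the four quantities
\begin{alignat*}{2}
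&\delta_1=t^{-\eta}w=t^{(1+2\beta-3\eta)/4},&\qquad
&\delta_2=(t\omega)^{-1}=t^{(\eta-1)/2},\\
&\delta_3=t^{\eta-1-\beta}w=t^{(5\eta-3-2\beta)/4},&
&\delta_4=\omega w=t^\beta/w=t^{(2\beta-1-\eta)/4}
\end{alignat*}
are negative powers of $t$. Fix $\delta>0$ such that all of them are at
most $t^{-2\delta}$ for $t\geq1$. We work in the region
$|s|\leq2t^\delta$, with $t$ large. There the support conditions of Lemma
\ref{frozen} hold. The arguments of $\zeta_+$ and $\zeta_-$ are
$O(\delta_1|s|)$ and $O(\delta_4|s|)$, respectively, so that
\begin{equation}\label{local}
\begin{aligned}
g&=(vt-y)^{-\beta}-(vt-y)^{-1-\eta}|z'|^2,\\
W&=cy^{-\kappa}+cy^{-1-1/\eta}|x'-z'|^2.
\end{aligned}
\end{equation}
We set
\[
g_0=(vt)^{-\beta},\qquad G=(g-g_0)M+W-\beta pg_0y/t,\qquad
\Lambda=G_{11}|_{s=0},
\]
and make the ansatz
\begin{equation}\label{ansatz}
\begin{aligned}
&f=e^{i\Theta}\p{F_1e_1+\delta_4F_2e_2},\\
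&\Theta=pg_0y-\int_{t_0}^t(\lambda g_0+\Lambda+\omega\theta)\,dt,
\end{aligned}
\end{equation}
with unknown complex valued functions $F_j(t,v,s)$ and $\theta(t,v)$. In
the variables $(t,s)$ we have
\begin{multline}\label{conj}
e^{-i\Theta}(K_v-i\partial_t)e^{i\Theta}
=g_0(pA+M-\lambda)+w^{-1}AD_{s_1}\\
+G-\Lambda+\omega(T_s-\theta+\mathcal N).
\end{multline}
Here $T_s$ is $T$ with $D_{s'}$ in place of $(D_{x'},D_{z'})$, and
\[
\mathcal N=\frac1{i\omega}\p{\partial_t-\frac{\dot Y}w\partial_{s_1}
-\frac{\dot w}ws_1\partial_{s_1}
+\frac{\dot\omega}{2\omega}s'\cdot\partial_{s'}}.
\]
Thus $\mathcal N$ is a linear combination of $\delta_2t\partial_t$,
$\delta_2s_j\partial_{s_j}$ and $\delta_3\partial_{s_1}$, with
coefficients depending only on $v$.

Let us expand $G$. By \eqref{local} and $M_{11}=\lambda$,
\begin{align*}
G_{11}={}&\left[cy^{-\kappa}+\beta(\lambda-vp)(vt)^{-1-\beta}y\right]\\
&+\left[cy^{-1-1/\eta}|x'-z'|^2-\lambda(vt-y)^{-1-\eta}|z'|^2\right]\\
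&+\lambda\left[(vt-y)^{-\beta}-g_0-\beta(vt)^{-1-\beta}y\right].
\end{align*}
The first bracket has a critical point at $y=Y$. Its second derivative
there is a positive multiple of $t^{-1-\beta-\eta}=\omega/w^2$. In the
second bracket, $Y^{-1-1/\eta}$ and $(vt)^{-1-\eta}$ are positive
multiples of $\omega^2$, and $y/t=O(\delta_2^2)$. The third bracket
differs from its value at $y=Y$ by
$O(t^{-2-\beta}Yw|s|)=O(\omega\delta_2\delta_3|s|)$. Using \eqref{sign},
we obtain
\begin{equation}\label{G11}
\omega^{-1}(G_{11}-\Lambda)
=Q_v(s)+O\big((\delta_1+\delta_2)\jp s^3\big),
\end{equation}
where $Q_v$ is a positive definite quadratic form, smooth in $v$ and
independent of $t$. Since $\kappa\eta=1+\beta-\eta$, we also have
$G=O(t^{\eta-1-\beta}+\omega|s|^2)$, that is,
\begin{equation}\label{Gall}
wG=O(\delta_3+\delta_4|s|^2).
\end{equation}
The bounds \eqref{G11} and \eqref{Gall} persist, with $\jp s$ in place of
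$|s|$, under repeated application of $t\partial_t$, $\partial_v$ and
$\partial_s$.

Taking components in \eqref{conj}, we find
\begin{equation}\label{res}
(K_v-i\partial_t)f=e^{i\Theta}\p{\omega E_1e_1+w^{-1}E_2e_2},
\end{equation}
where $E=(E_1,E_2)$ and $F=(F_1,F_2)$ are related by
\begin{align*}
&E=E(F,\theta)=(P_v+R)F-\theta\,(F_1,\delta_4^2F_2),\\
&P_v=\begin{pmatrix}T_s+Q_v&A_{12}D_{s_1}\\
A_{12}D_{s_1}&-dv^{-\beta}\end{pmatrix},
\end{align*}
and the entries of $R$ are
\begin{align*}
&R_{11}=\omega^{-1}(G_{11}-\Lambda)-Q_v+\mathcal N,\qquad
R_{12}=R_{21}=wG_{12},\\
&R_{22}=\delta_4\p{A_{22}D_{s_1}+w(G_{22}-\Lambda)
+(T_s+\mathcal N)\,\delta_4}.
\end{align*}
We multiply $R$ from the left by a smooth function of $t^{-\delta}s$
which equals $1$ for $|s|\leq t^\delta$ and vanishes for
$|s|\geq2t^\delta$.

Let $\mathcal S^r$ be the class of smooth functions $F(t,v,s)$ such that,
for all $j$ and $l$, the family $t^{-r}(t\partial_t)^j\partial_v^lF$ is
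bounded in the Schwartz space. Let $S^r$ be the corresponding class of
functions of $(t,v)$ alone. By \eqref{G11} and \eqref{Gall}, $R$ maps
$\mathcal S^r$ into $\mathcal S^{r-\delta}$ for every $r$.

Eliminating the second component from $P_v$ gives the harmonic oscillator
\[
O_v=d^{-1}v^\beta A_{12}^2D_{s_1}^2+T_s+Q_v(s).
\]
Let $\theta_0(v)$ be its lowest eigenvalue, let $F_1^0$ be its positive
normalised ground state, and let
$F_2^0=d^{-1}v^\beta A_{12}D_{s_1}F_1^0$.
\medskip
\begin{lem}\label{iter}
For every $j\geq1$ there are $F\in F^0+\mathcal S^{-\delta}$ and
$\theta\in\theta_0+S^{-\delta}$ such that
$E(F,\theta)\in\mathcal S^{-j\delta}$.
\end{lem}
\begin{proof}
For $j=1$ we take $(F^0,\theta_0)$. Suppose that
$E=E(F,\theta)\in\mathcal S^{-j\delta}$. We solve
\[
P_v\tilde F-\theta_0(\tilde F_1,0)-\tilde\theta\,(F_1^0,0)=-E.
\]
The second row gives
$\tilde F_2=d^{-1}v^\beta(A_{12}D_{s_1}\tilde F_1+E_2)$, and the first
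row becomes
\[
(O_v-\theta_0)\tilde F_1
=\tilde\theta F_1^0-E_1-d^{-1}v^\beta A_{12}D_{s_1}E_2.
\]
We choose $\tilde\theta\in S^{-j\delta}$ so that the right hand side is
orthogonal to $F_1^0$. The eigenvalue $\theta_0$ is simple, and the
reduced resolvent of $O_v$ acts continuously on the Schwartz space and
depends smoothly on $v$. Hence there is a solution
$\tilde F\in\mathcal S^{-j\delta}$. Every remaining term of
$E(F+\tilde F,\theta+\tilde\theta)$ contains $\tilde F$ or $\tilde\theta$
together with one further factor of order $-\delta$, and so belongs to
$\mathcal S^{-(j+1)\delta}$.
\end{proof}
\medskip
We apply Lemma \ref{iter} with $j\delta\geq2$. We then multiply $F$ by a
cutoff function of $t^{-\delta}s$ which is supported in the unit ball and
equals $1$ near the origin. This changes $F$ and $E$ by elements of
$\bigcap_r\mathcal S^r$, and \eqref{res} is now valid everywhere. For
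large $t_0$ we get
\[
\n f\asymp|e^{i\Theta}|\,w^{1/2}\omega^{-(n-1)/2},\qquad
\n{(K_v-i\partial_t)f}\leq Ct^{-2}\n f,
\]
where $|e^{i\Theta}|$ depends only on $(t,v)$. Since $K_v$ is symmetric,
it follows that $|\partial_t\log\n f|\leq Ct^{-2}$. Therefore $\n f$
converges uniformly to a positive continuous function, and \eqref{feq}
holds.

Finally, the integrand in \eqref{ansatz} belongs to $S^{-\beta}$. Thus,
at fixed $(t,x',z)$, the derivatives in $v$ of $\Theta$ and $s_1$ are
$O(t^{1-\beta})$, where we use $t/w=\delta_4t^{1-\beta}$. Both functions
are affine in $z_1$, with slopes in $S^{-\beta}$. Each derivative in
$(x',z')$ produces a factor $\omega^{1/2}\leq t^{-\beta/2}$. This gives
\eqref{fder}, and proves Lemma \ref{frozen} and Proposition \ref{model}.

\section{Extra channels}\label{S3}
We now explain how the model produces an extra channel for $N=3$ or
$N=4$. Let $R_j$ be the centre of mass of the first $j$ particles. We use
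the Jacobi coordinates
\[
z=r_{N-1}-R_{N-2},\qquad x=\frac{r_N-R_{N-1}}\rho,\qquad
\rho=\frac{m_1+\dots+m_{N-2}}{m_1+\dots+m_{N-1}},
\]
and also $\xi=R_2-r_1$ if $N=4$. Then
\begin{equation}\label{jac}
r_N-r_{N-1}=\rho(x-z),\qquad r_N-R_{N-2}=\rho x+(1-\rho)z.
\end{equation}
After multiplying $H$ by a positive constant, we may assume that the
kinetic energy is
\[
\frac1{2\mu}D_x^2+\frac12D_z^2+\frac1{2\mu_0}D_\xi^2
\]
with some $\mu,\mu_0>0$, the last term being absent if $N=3$. We regard
$H$ as an operator on $L^2(\R^{2n};\mathcal K)$, where $\mathcal K=\C$ if
$N=3$ and $\mathcal K=L^2(\R^n_\xi)$ if $N=4$.

We consider row vectors $J(z)=(J_+(z),J_-(z)):\C^2\to\mathcal K$ which
are defined and smooth for large $z_1$. If $N=4$, we require them to be
smooth with values in $H^2(\R^n_\xi)$. Given a unit vector $\chi_0$, we
set
\[
J^0(z)=(e^{ikz_1}\chi_0,\;e^{-ikz_1}\chi_0).
\]
\begin{prop}\label{crit}
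Suppose that $\n{J(z)}\leq Cz_1^\sigma$ with $\sigma<2\beta-1$. Suppose
also that there are $E_*\in\R$ and $\epsilon>0$ such that
\begin{equation}\label{hyp}
\n{(J-J^0)\Phi_a}\to0,\qquad
\n{(H-E_*)J\Phi_a-JK\Phi_a}\leq Ct^{-1-\epsilon}
\end{equation}
for every $a\in C_0^\infty(I)$. Then $H$ has an extra channel. The same
is true after any number of non-interacting particles is added.
\end{prop}
\begin{proof}
By \eqref{eq} and \eqref{hyp}, the derivative of
$e^{it(H-E_*)}J\Phi_a(t)$ is integrable in norm. Hence the limit
\[
\Omega a=\lim_{t\to\infty}e^{it(H-E_*)}J\Phi_a(t)
=\lim_{t\to\infty}e^{it(H-E_*)}J^0\Phi_a(t)
\]
exists. The cross term in $\n{J^0\Phi_a}^2$ contains the factor
$e^{2ikz_1}$, and is $O(t^{-\beta})$ by integration by parts and
\eqref{der}. Thus $\n{\Omega a}=\n{\nu a}$.

Since $\sigma<\beta$, the second estimate in \eqref{eq} shows that
$(H-E_*)J\Phi_a-J\Phi_{\tilde a}\to0$. As $H$ is closed, we obtain
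\[
H\Omega a=\Omega\big((E_*+\mu v^2/2)a\big).
\]
By iteration, the spectral measure of $\Omega a$ has the same moments as
the image of $|\nu a|^2dv$ under $v\mapsto E_*+\mu v^2/2$. The latter has
compact support, so the two measures coincide, and $\Omega a$ lies in the
absolutely continuous subspace.

Let $\psi$ satisfy \eqref{scat}, and write
$\psi_t=\chi\otimes e^{-iS(t,D_{\mathcal C})}u$. It remains to show that
$(J^0\Phi_a(t),\psi_t)\to0$. We call every pair of particles
{\it separating}, except for the pair $(1,2)$ when $N=4$. By \eqref{supp}
and \eqref{jac}, the distance of a separating pair tends to infinity in
probability in the state $J^0\Phi_a(t)$. If a cluster of $\mathcal C$
contains such a pair, then the distribution of this distance in the state
$\psi_t$ is independent of $t$, and the claim follows.

Otherwise, translation in $z_1$ moves each cluster rigidly, so that
$D_{z_1}$ is a non-zero linear function of $D_{\mathcal C}$. Its
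distribution in the state $\psi_t$ is therefore absolutely continuous and
independent of $t$. On the other hand, \eqref{der} gives
\[
\n{(D_{z_1}^2-k^2)J^0\Phi_a(t)}\to0.
\]
The claim follows on splitting the inner product according to whether
$D_{z_1}$ lies in a small neighbourhood of $\{\pm k\}$ or not.

If non-interacting particles are added, the new Hamiltonian is
$H\otimes1+1\otimes H_{\rm free}$, and we take $\Omega a\otimes u_0$ with
any $u_0\neq0$. This vector is again absolutely continuous. Each added
particle must form a cluster by itself in \eqref{scat}, since otherwise
the internal Hamiltonian has no eigenfunction. The two arguments above
then apply unchanged.
\end{proof}
\medskip
Condition \eqref{hyp} will be checked by the Leibniz rule. Let
$h=\frac12D_z^2+\mathcal V(z)$, where $\mathcal V(z)$ acts in
$\mathcal K$, and let $\tilde H=\frac1{2\mu}D_x^2+h+W(x-z)$. Since $J$
commutes with $D_x$ and $W$, we have
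\begin{equation}\label{leib}
\begin{aligned}
(\tilde H-E_*)J\Phi-JK\Phi
={}&\big[(h-E_*)J-gJM\big]\Phi\\
&+\big[D_{z_1}J-kJ\Sigma\big]D_{z_1}\Phi\\
&+\big[D_{z'}J\big]\cdot D_{z'}\Phi+\tfrac12JD_{z_1}^2\Phi,
\end{aligned}
\end{equation}
where the derivatives in brackets act on $J$ only. We note that
$D_{z_1}J^0=kJ^0\Sigma$.

\section{Wigner-von Neumann potentials}\label{S4}
For an oscillating potential the function $J$ is explicit, and we obtain
the following form of Theorem \ref{thm2}:
\medskip
\begin{thm}\label{wvn}
Let $n=1$ and $N=3$. Let $k,\epsilon>0$, let
$\gamma,c\in\R\setminus0$, and assume \eqref{range}. Suppose that, as
$y\to+\infty$,
\begin{gather*}
V_{12}(y)=2\gamma y^{-\beta}\cos2ky+O(y^{-1-\epsilon}),\\
V_{23}(y)=cy^{-\kappa}+O(y^{-3/2}),\qquad V_{13}(y)=O(y^{-1-\epsilon}).
\end{gather*}
Then $H$ has an extra channel.
\end{thm}
\begin{proof}
The normalisation of Section \ref{S3} and the factor $\rho$ in
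\eqref{jac} only multiply $\gamma$ and $c$ by positive constants. Keeping
the same letters, we use case (B) of the model, and set
\[
h=\tfrac12D_z^2+2\gamma z^{-\beta}\cos2kz,\qquad E_*=k^2/2,\qquad
\chi_0=1.
\]
On the set \eqref{supp} we have
$H-\tilde H=O(t^{-1-\epsilon}+t^{-3\eta/2})$, and $\eta>2/3$ by
\eqref{eta}. We take
\[
J_\pm=e^{\pm ikz}-\frac\gamma{4k^2}z^{-\beta}e^{\pm3ikz}.
\]
Since $(\frac12D_z^2-E_*)e^{\pm3ikz}=4k^2e^{\pm3ikz}$, the third
harmonics cancel to leading order, and
\[
(h-E_*)J_\pm=\gamma z^{-\beta}J_\mp+O(z^{-2\beta}).
\]
Furthermore $J-J^0$ and $D_zJ-kJ\Sigma$ are $O(z^{-\beta})$. By
\eqref{der}, every term on the right of \eqref{leib} has norm
$O(t^{-2\beta})$. As $2\beta>1$, Proposition \ref{crit} applies with
$\sigma=0$.
\end{proof}

\section{Integrable pair potentials}\label{S5}
The grating of Section \ref{S4} is not absolutely integrable. We will
imitate it by a much sparser potential, acting on one particle of a bound
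pair. At the excitation threshold of the pair, this potential drives a
standing wave of large amplitude in the excited channel. The standing
wave acts back on the ground channel, and so multiplies the strength of
the potential.
\medskip
\begin{thm}\label{main}
Let $n\geq1$, let $N\geq4$, let $m_1,\dots,m_N>0$, and let
$0<\varepsilon\leq1/25$. There are $\kappa>1$ and smooth potentials with
\begin{gather*}
V_{12}\in C_0^\infty(\R^n),\qquad
0\leq V_{34}(y)\leq C\jp y^{-\kappa},\\
|V_{13}(y)|\leq C\jp y^{-1+6\varepsilon},\qquad
\int_0^\infty\jp r^{\varepsilon/2}\sup_{|y|=r}|V_{13}(y)|\,dr<\infty,
\end{gather*}
such that $H$, with all other $V_{ij}$ equal to zero, has an extra
channel. The last integral can be made arbitrarily small while $V_{12}$
and $V_{34}$ are kept fixed.
\end{thm}
\medskip
We prove this by verifying the assumptions of Proposition \ref{crit} for
$N=4$. We set $\beta=1-\varepsilon$, fix $\kappa$ as in \eqref{range},
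and take $c=1$. We define $V_{34}(\rho y)$ as $W(y)$ multiplied by a
smooth non-negative function of $y_1$ which vanishes for $y_1\leq1/2$ and
equals $1$ for $y_1\geq1$. Since $|y'|\leq Cy_1$ on its support, it has
the stated decay. The potential $V_{12}(r_2-r_1)=V_0(\xi)$ is provided by
the following lemma:
\medskip
\begin{lem}\label{dimer}
There is a real $V_0\in C_0^\infty(\R^n)$ such that the two lowest
eigenvalues $\mathcal E_0<\mathcal E_1<0$ of
$h_0=\frac1{2\mu_0}D_\xi^2+V_0$ are simple, and their real normalised
eigenfunctions $\chi_0,\chi_1$ satisfy
\[
\tau=\int\chi_0\chi_1e^{ik\xi_1}\,d\xi\neq0,\qquad
\text{where }k=\sqrt{2(\mathcal E_1-\mathcal E_0)}.
\]
\end{lem}
\begin{proof}
Let $Q(\xi)=\xi_1^2+4|\xi'|^2$. The two lowest eigenvalues of
$\frac1{2\mu_0}D_\xi^2+Q$ are simple. The product of their eigenfunctions
is a multiple of $\xi_1$ times a Gaussian, so the corresponding integral
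is not zero. Take a smooth function $\Gamma$ with $0\leq\Gamma'\leq1$,
$\Gamma(r)=r$ for $r\leq-1$, and $\Gamma(r)=0$ for $r\geq1$. Set
$V_0=\Gamma(Q-L)$.

As $L\to\infty$, the function $V_0+L$ increases to $Q$, and the essential
spectrum of $h_0+L$ starts at $L$. By the min-max principle the three
lowest eigenvalues of $h_0+L$ are at most those of the oscillator. Their
eigenfunctions are bounded in $H^1$ and have mass $O(1/r)$ in $\{Q>r\}$
for $r\leq L-1$. Hence they converge in $L^2$, along subsequences, to
orthonormal eigenfunctions of the oscillator. It follows that the three
eigenvalues converge to those of the oscillator, and so do the first two
eigenfunctions, up to sign. Any large $L$ will do.
\end{proof}
\medskip
This fixes $k$ and $\chi_0$, and we put $E_*=\mathcal E_1$. To define
$V_{13}$, take a real function $\phi\in C_0^\infty((-1,1))$, $\phi\neq0$,
and set
\begin{gather*}
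\alpha=\tfrac12-5\varepsilon,\qquad \ell_j=j^{1/\alpha},\\
\varphi(r)=\sum_{j\geq j_0}\ell_j^{2\varepsilon}\,
\phi\big(\ell_j^{2\varepsilon-1/2}(r-\ell_j)\big).
\end{gather*}
Near a large $r$ the bumps have width $\asymp r^{1/2-2\varepsilon}$ and
spacing $\asymp r^{1/2+5\varepsilon}$. They are disjoint if $j_0$ is
large, and
\begin{equation}\label{phi}
|\varphi^{(l)}(r)|\leq C_l\,r^{2\varepsilon-l(1/2-2\varepsilon)}.
\end{equation}
With $q$ from \eqref{gW}, we define
\[
b(y)=\tfrac12\varphi''(y_1)q(y),\qquad
V_{13}(y)=2b(y)\operatorname{Re}\big(\tau^{-1}e^{iky_1}\big).
\]
On the support of $q$ we have
$0\leq|y|-y_1\leq y_1^{\eta-\beta}$, and $\eta-\beta<\varepsilon/2$.
Hence $|V_{13}(y)|\leq C\jp y^{6\varepsilon-1}$, and the $j$-th bump lies
in a spherical shell of thickness $O(\ell_j^{1/2-2\varepsilon})$.
Therefore
\[
\int_0^\infty\jp r^{\varepsilon/2}\sup_{|y|=r}|V_{13}(y)|\,dr
\leq C\sum_{j\geq j_0}\ell_j^{9\varepsilon/2-1/2}
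=C\sum_{j\geq j_0}j^{-1-\varepsilon/(2\alpha)},
\]
which is finite and tends to zero as $j_0\to\infty$.

Although $\varphi''$ is integrable, the product $\varphi\varphi''$ has a
non-integrable mean, and this mean will be the grating:
\medskip
\begin{lem}\label{mean}
Let $\gamma=-\frac\alpha2\n{\phi'}_{L^2}^2<0$. For $r\geq1$ we have
\[
\tfrac12\varphi\varphi''=\gamma r^{-\beta}+Z'(r),
\]
where $Z=O(r^{6\varepsilon-1/2})$, $Z'=O(r^{8\varepsilon-1})$ and
$Z''=O(r^{10\varepsilon-3/2})$.
\end{lem}
\begin{proof}
The integral of $\frac12\varphi\varphi''$ over the $j$-th bump is
\[
-\tfrac12\n{\phi'}_{L^2}^2\,\ell_j^{6\varepsilon-1/2}
=\frac\gamma\alpha\,j^{\varepsilon/\alpha-1},
\]
and the integral of its absolute value is of the same order. The sum over
$j\leq m$ is
$(\gamma/\varepsilon)\ell_m^\varepsilon+C_0+O(\ell_m^{6\varepsilon-1/2})$
with a constant $C_0$. Since also
$\ell_{m+1}^\varepsilon-\ell_m^\varepsilon=O(\ell_m^{6\varepsilon-1/2})$,
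the function
\[
Z(r)=\int_0^r\tfrac12\varphi\varphi''
-\frac\gamma\varepsilon r^\varepsilon-C_0
\]
satisfies the first bound. The other two follow from \eqref{phi}.
\end{proof}
\medskip
We use case (A) of the model with this $\gamma$. Since $r_3-r_1=z+\xi$,
we have $H=\tilde H$ on the set \eqref{supp}, with
\[
h=\tfrac12D_z^2+h_0+V_{13}(z+\xi).
\]
Let $\varrho(z_1)=|\varphi(z_1)|+z_1^{6\varepsilon-1/2}$.
\medskip
\begin{lem}\label{modes}
There is $J(z)$ such that, for $z_1\geq1$,
\begin{gather}
\n{J-J^0}+\n{D_{z_1}(J-J^0)}+z_1^{1/2}\n{D_{z'}J}\leq C\varrho,
\label{J1}\\
\n{(h-E_*)J-gJM}
\leq C\big(z_1^{-\beta}\varrho+z_1^{12\varepsilon-3/2}\big).\label{J2}
\end{gather}
\end{lem}
\begin{proof}
We use \eqref{phi} throughout, together with the fact that each
derivative of $q$ in $z_1$ gains a factor $z_1^{-1}$, and each derivative
in $z'$ gains at least $z_1^{-1/2}$. Set
\[
u(\xi)=\tau^{-1}e^{ik\xi_1},\qquad
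U=e^{ikz_1}u+e^{-ikz_1}\bar u,
\]
so that $\int\chi_0\chi_1u=\int\chi_0\chi_1\bar u=1$. The bound
$|\nabla b(y)|\leq C\jp y^{8\varepsilon-3/2}$ and Peetre's inequality
give
\begin{equation}\label{taylor}
\begin{aligned}
&|V_{13}(z+\xi)-b(z)U|\leq C\jp\xi^3z_1^{8\varepsilon-3/2},\\
&|V_{13}(z+\xi)|\leq C\jp\xi z_1^{6\varepsilon-1}.
\end{aligned}
\end{equation}
The weights are harmless, since all functions of $\xi$ to which these
bounds are applied decay exponentially. We write $\equiv$ for equality up
to a term whose norm in $\mathcal K$ is bounded by the right hand side of
\eqref{J2}. As $\mathcal E_0+k^2/2=E_*=\mathcal E_1$, we obtain
\begin{equation}\label{three}
\begin{aligned}
(h-E_*)\big(e^{\pm ikz_1}\chi_0\big)&\equiv bUe^{\pm ikz_1}\chi_0,\\
(h-E_*)\big(\varphi q\chi_1\big)&\equiv-b\chi_1+b\varphi qU\chi_1,\\
(h-E_*)\big(\tfrac2kZq^2\sin(kz_1)\chi_0\big)
&\equiv-2Z'q^2\cos(kz_1)\chi_0.
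\end{aligned}
\end{equation}
Indeed, the errors in the first two lines are
$O(z_1^{10\varepsilon-3/2}+|\varphi|/z_1)$. Those in the third line are
$O(|Z''|+(|Z|+|Z'|)/z_1+z_1^{6\varepsilon-1}|Z|)$.

By Lemma \ref{mean} we have $b\varphi q=\gamma g+Z'q^2$. Hence the sum of
the right hand sides of \eqref{three} is
\begin{multline}\label{sum}
2\gamma g\cos(kz_1)\chi_0+b\big(Ue^{\pm ikz_1}\chi_0-\chi_1\big)\\
+b\varphi q\big(U\chi_1-2\cos(kz_1)\chi_0\big).
\end{multline}
We remove the last two terms by a correction. Let
$L_j=h_0-E_*+j^2k^2/2$. The kernel of $L_0$ is spanned by $\chi_1$, that
of $L_{\pm1}$ by $\chi_0$, and $L_{\pm2}$ is invertible. By the
normalisation of $u$, the last two terms of \eqref{sum} form a finite sum
\[
\sum B(z)e^{ijkz_1}\psi(\xi),\qquad
B\in\{b,\,b\varphi q\},\quad|j|\leq2,\quad\psi\perp\ker L_j.
\]
The reduced inverse of $L_j$ is bounded. The function $L_j^{-1}\psi$
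decays exponentially, because $\psi$ does, $V_0$ has compact support, and
$j^2k^2/2-E_*>0$. We set
\[
J_\pm=e^{\pm ikz_1}\chi_0+\varphi q\chi_1
+\tfrac2kZq^2\sin(kz_1)\chi_0-\sum Be^{ijkz_1}L_j^{-1}\psi.
\]
We have $B=O(z_1^{8\varepsilon-1})$, and the first and second derivatives
of $B$ are $O(z_1^{10\varepsilon-3/2})$. Together with \eqref{taylor},
this shows that
$(h-E_*)(Be^{ijkz_1}L_j^{-1}\psi)\equiv Be^{ijkz_1}\psi$. Estimate
\eqref{J1} can be read off from the definition of $J_\pm$, and then
\[
(h-E_*)J_\pm\equiv2\gamma g\cos(kz_1)\chi_0\equiv\gamma g(J_++J_-).
\]
Since $\gamma_0=\gamma$, this is \eqref{J2}.
\end{proof}
\medskip
The function $\varrho$ is unbounded, but it is small on average, and
$\Phi_a$ varies too slowly to concentrate on the bumps. More precisely,
let $\mathcal I$ be an interval of length $t^\beta$ in the region
$z_1\asymp t$. Since $\beta>1/2+5\varepsilon$, the bumps occupy a
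proportion $O(t^{-7\varepsilon})$ of $\mathcal I$, and so
\[
t^{-\beta}\int_{\mathcal I}\varrho^2\,dz_1
\leq C\big(t^{4\varepsilon-7\varepsilon}+t^{12\varepsilon-1}\big)
\leq Ct^{-3\varepsilon}.
\]
We combine this with the Sobolev inequality
\[
\sup_{\mathcal I}|F|^2\leq2t^{-\beta}\int_{\mathcal I}
\big(|F|^2+t^{2\beta}|D_{z_1}F|^2\big)\,dz_1,
\]
sum over such intervals, and integrate in the other variables. By
\eqref{der}, we obtain
\begin{equation}\label{avg}
\n{\varrho\,D_{z_1}^jD_{z'}^l\Phi_a}
\leq Ct^{-3\varepsilon/2-(j+|l|/2)\beta}.
\end{equation}

We can now check the assumptions of Proposition \ref{crit}. By \eqref{J1}
we have $\n J\leq Cz_1^{2\varepsilon}$, and $2\varepsilon<2\beta-1$. By
\eqref{J1} and \eqref{avg} we have $\n{(J-J^0)\Phi_a}\to0$. Finally, by
Lemma \ref{modes}, \eqref{der} and \eqref{avg}, the norms of the four
terms on the right of \eqref{leib} are bounded by constant multiples of
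\[
t^{-1-\varepsilon/2}+t^{12\varepsilon-3/2},\qquad
t^{-1-\varepsilon/2},\qquad t^{-1-\varepsilon},\qquad
t^{-2+4\varepsilon},
\]
respectively. Since $\varepsilon\leq1/25$, all of them are
$O(t^{-1-\varepsilon/2})$. Hence $H$ has an extra channel for every
$N\geq4$. This proves Theorem \ref{main}, and with it Theorem \ref{thm1}.

\end{document}
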